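\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\w}{\omega}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
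\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Nm}{Nm}

\title[Universality of Horocycle Orbit Closures]{Veech Surfaces and the Universality of Horocycle Orbit Closures on Moduli Spaces of Abelian Differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Orbit closures of $\SL(\R)$ on strata of translation surfaces are manifolds. Chaika, Smillie, and Weiss showed that this fails for the horocycle flow, using foliations that are not uniquely ergodic. We show that the failure is much more severe, and that it persists under unique ergodicity. Every real number $d\geq 49$ is the Hausdorff dimension of a horocycle orbit closure, and a single stratum can realize an interval of dimensions. Every compact subset of $\R^n$ occurs as a local cross-section to the limit set of the horocycle orbit of a surface with uniquely ergodic horizontal foliation. The examples are obtained by shearing a Veech surface along a pseudo-Anosov foliation whose closed geodesic maximizes the growth of a piece of the Kontsevich--Zorich cocycle.
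\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the topological dynamics of the horocycle flow on moduli spaces of translation surfaces. We construct orbit closures of any sufficiently large Hausdorff dimension (Theorem~\ref{thm:dimension}), and orbit closures with arbitrarily prescribed local structure (Theorem~\ref{thm:universal}). Both constructions start from one orbit in genus $13$, whose closure we determine completely (Theorem~\ref{thm:model}) by solving an optimization problem for the monodromy of a Veech surface (Theorem~\ref{thm:extremal}). The results bear on the search for an analogue of Ratner's orbit closure theorem, which we recall first.

\subsection{Horocycle orbits in moduli spaces}

A \emph{translation surface} is a compact Riemann surface with a non-zero holomorphic $1$-form. Those of unit area with zeros of prescribed orders form a \emph{stratum}. The group $G=\SL(\R)$ acts on each stratum, and its subgroups
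\[
A=\left\{g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix}\right\},
\qquad
U=\left\{u(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix}\right\}
\]
define the geodesic and horocycle flows. The horocycle flow preserves the horizontal measured foliation of a surface. A surface is a \emph{Veech surface} if its stabilizer in $G$ is a lattice; its $G$-orbit is then closed.

By the work of Eskin, Mirzakhani, and Mohammadi~\cite{EM,EMM}, closures of orbits of $G$, and of $AU$, are manifolds which are linear in period coordinates, and there are only countably many of them. On homogeneous spaces of finite volume, Ratner~\cite{Ratner} proved that closures of $U$-orbits are already manifolds.

\subsection{Motivating problems}

How much of Ratner's theorem survives on strata is a central question in the subject. Minimal sets of $U$ are tori of horizontally periodic surfaces~\cite{SW}. Rigidity theorems for $U$ hold on spaces of branched covers of Veech surfaces~\cite{EMaM}, and on the eigenform loci in genus two~\cite{CW,BSW}. A surface lying on a closed geodesic has the same orbit closure under $U$ as under $G$~\cite{HW}.

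In the other direction, Chaika, Smillie, and Weiss~\cite{CSW} found orbit closures in $\Hcal(1,1)$ whose Hausdorff dimension lies in $[5.5,6)$. These form a single family, permuted by $g_t$. They are made of \emph{tremors}, which shear a surface horizontally according to an invariant transverse measure. If the horizontal foliation is uniquely ergodic, the only tremor is the horocycle flow itself. This leaves room for a modified rigidity theorem, in either of the following forms.

\begin{problem}\label{prob:countable}
Do the $U$-orbit closures in a stratum fall into countably many families, the members of each family being diffeomorphic images of one another?
\end{problem}

\begin{problem}\label{prob:UE}
Is $\overline{Uq}$ a manifold, or at least a countable union of manifolds, whenever the horizontal foliation of $q$ is uniquely ergodic?
\end{problem}

Our starting point is the work of Chaika and Khalil~\cite{CK}. They study expanding twist tori by linearizing the dynamics near the orbit of a Veech surface, and following the \emph{direction} of the normal displacement. Among their examples are the surfaces of Matheus and Yoccoz~\cite{MY}, whose cohomology has a piece on which the affine group is unbounded, although Dehn twists act with finite order. We work with a surface having the same feature, and follow the \emph{size} of the normal displacement.

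\subsection{Main results}

We answer both problems in the negative. The strata in the statements below have no marked points. Throughout the article,
\begin{equation}\label{eq:lambda}
\tau=\frac{1+\sqrt5}{2},\qquad \kappa=\sqrt{2\cos(2\pi/7)-1},\qquad
\lambda=\frac{\arsinh(\kappa/2)}{\log\tau}=0.511202\ldots
\end{equation}

\subsubsection{Orbit closures of prescribed dimension}

\begin{theoremAlph}\label{thm:dimension}
For every integer $k\geq4$, there is a stratum which contains a $U$-orbit closure of Hausdorff dimension $d$ for each real number $d$ with
\[
4+(3+1/\lambda)k\leq d<1+(2+2/\lambda)k .
\]
In particular, every real number $d\geq49$ is the Hausdorff dimension of a horocycle orbit closure.
\end{theoremAlph}

\subsubsection{Orbit closures with prescribed cross-section}

\begin{theoremAlph}\label{thm:universal}
\begin{enumerate}
\item\label{item:B1} For every $n\geq1$, there is a stratum $\Hcal$ with the following property. For every non-empty compact set $K\subset\R^n$, there are a surface $q\in\Hcal$ with uniquely ergodic horizontal foliation, and an open set $O\subset\Hcal$, such that
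\[
O\cap\big(\overline{Uq}\setminus Uq\big)\cong K\times(-1,1).
\]
The homeomorphism is the restriction of a map which is affine and injective in period coordinates, and the segments $\{\ast\}\times(-1,1)$ correspond to horocycle arcs.
\item\label{item:B2} There is a surface $q$ with uniquely ergodic horizontal foliation such that $\overline{Uq}$ has Hausdorff dimension $4+3/\lambda=9.868\ldots$
\end{enumerate}
\end{theoremAlph}

\begin{rem}
\begin{enumerate}
\item The surfaces in Theorem~\ref{thm:universal} satisfy Masur's criterion: $g_{-t}q$ returns to a compact set at arbitrarily large times $t$. Part~\eqref{item:B1} shows that every number in $[1,n+1]$ is the dimension of a relatively open subset of the orbit closure of such a surface.
\item The surfaces in Theorem~\ref{thm:dimension} have horizontal saddle connections, and their horizontal foliations are not minimal; cf.~Question~\ref{q:UE}.
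\end{enumerate}
\end{rem}

\subsection{A model orbit closure}

Both theorems are built on the following example.

\begin{thm}\label{thm:model}
There are a closed $G$-orbit $\Vcal\subset\Hcal(6,6,6,6)$ and a surface $q\notin\Vcal$ in the same stratum, whose horizontal foliation is an invariant foliation of a pseudo-Anosov map, such that:
\begin{enumerate}
\item $\overline{Uq}$ is the union of $\Vcal$ and countably many $U$-orbits, and is not locally connected;
\item the orbit $Uq$ equidistributes with respect to the $G$-invariant probability measure on $\Vcal$;
\item there is a neighborhood of $q$ which does not contain $u(s)q$ for any large $|s|$.
\end{enumerate}
\end{thm}

The last item gives a negative answer to the question on recurrence in~\cite[\S1.7]{CK}, even for pseudo-Anosov foliations.

\subsection{An extremal closed geodesic}

The orbit $\Vcal$ is generated by a square-tiled surface $S$, described in Section~\ref{sec:example}. Its affine group $\G$ preserves a two-dimensional subspace $W\subset H^1(S;\C)$, on which it acts projectively through the $(2,3,7)$ triangle group. Let $\phi\in\G$ have derivative $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Let $y$ and $v$ be expanding eigenvectors of $\phi^*$ in the tautological plane and in $W$ respectively.

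\begin{thm}\label{thm:extremal}
There is $C>0$ such that $\norm{\g^*v}\leq C\norm{\g^*y}^{\lambda}$ for all $\g\in\G$.
\end{thm}

The two sides are comparable when $\g$ is a power of $\phi$. Thus no geodesic in $\Vcal$ expands $v$ faster than the closed geodesic of $\phi$ does. The analogous inequality holds with exponent $1$ for the class of a tremor, and with exponent $0$ for a real Rel class. The intermediate exponent is the source of all of our results.

\subsection{Organization of the article and proof ideas}

Section~\ref{sec:prelim} contains preliminaries, and Section~\ref{sec:example} introduces the surface $S$. In Section~\ref{sec:extremal}, we prove a strict form of Theorem~\ref{thm:extremal} by comparing two continued fraction expansions.

In Section~\ref{sec:model}, we take the translation structure $\w$ on $S$ with imaginary part $y$, and add $\Re v$ to its real part. This is the surface $q$ of Theorem~\ref{thm:model}. To reach $u(s)\w$ from $\w$, one can run the geodesic flow backwards along the closed geodesic, switch to another geodesic, and run forwards for the same time. The first leg contracts $v$ at the maximal rate, so the second leg can at best restore it. Hence, $Uq$ stays at bounded distance from $\Vcal$. It is far from $\Vcal$ only if the second leg also follows the closed geodesic, apart from a bounded number of short \emph{detours}. This is made precise in the key compactness statement, Proposition~\ref{prop:key}.

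In Section~\ref{sec:marked}, we add marked points. At the times corresponding to the most efficient detour, their positions read off an orbit of a hyperbolic toral automorphism. We are free to choose this orbit, and this gives Theorem~\ref{thm:universal}\eqref{item:B1}.

In Section~\ref{sec:dimension}, we show that the shear distorts the space of marked points into a snowflake, so that the part of the orbit closure far from $\Vcal$ has the larger dimension. Repeated detours prevent us from controlling that dimension on one surface. We therefore glue two copies along a slit, and use an arithmetic obstruction to show that they can be far from $\Vcal$ simultaneously only after a single detour. This gives Theorem~\ref{thm:dimension}.

Several ingredients come from earlier work. Shears by transverse H\"older distributions go back to Thurston and Bonahon~\cite{Bonahon}. The distribution we use is one of Bufetov's finitely additive measures~\cite{Bufetov}, and its construction is the Franks--Shub argument, as in~\cite{Fathi}. The efficiency of a detour is analogous to the slack used by Farre, Landesberg, and Minsky~\cite{FLM} to describe horocycle closures in $\Z$-covers of hyperbolic surfaces.

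\subsection{Further open questions}

\begin{ques}\label{q:UE}
Do surfaces with uniquely ergodic horizontal foliation realize uncountably many values of $\dim\overline{Uq}$?
\end{ques}

\begin{ques}
Our construction uses cohomology classes which vanish on the core curves of all cylinders. Suppose that $g_{-t}q$ accumulates, as $t\to\infty$, on a surface whose core curves span its homology. Is $\overline{Uq}$ the closure of a real Rel translate of a $G$-orbit closure?
\end{ques}

\section{Preliminaries and Notation}\label{sec:prelim}

\subsection{Strata}

In the proofs, we allow strata with unlabeled marked points. Our constructions produce families of surfaces of constant area, which we do not bother to normalize. Hausdorff dimension is computed in period coordinates. We use \emph{Masur's criterion}~\cite{Masur}: if $g_{-t}q$ returns to a compact subset of the stratum at arbitrarily large times, then the horizontal foliation of $q$ is minimal and uniquely ergodic.

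\subsection{Removing marked points}

\begin{lem}\label{lem:cover}
Let $\Hcal$ be a stratum with $m\geq2$ marked points. There are a stratum $\Hcal'$ without marked points and a proper $G$-equivariant map $\Pi:\Hcal\to\Hcal'$ which is linear and injective in period coordinates. If $m$ is odd, then $\Pi$ is injective.
\end{lem}

\begin{proof}
Given a surface $X$ with marked set $P$, let $\Pi(X,P)$ be the branched cover of $X$ with deck group $H=H_1(X\setminus P;\Z/2)$. It is ramified at every point above $P$. Saddle connections lift and project to saddle connections of the same length, so $\Pi$ is proper. In period coordinates, $\Pi$ is the pullback map.

Suppose that $H$ is not a Sylow $2$-subgroup of the translation automorphism group of the cover. Then $H$ has index two in a larger subgroup, so $X$ has a translation involution preserving $P$. Such an involution fixes no regular point, so $m$ is even. Hence, for odd $m$, we recover $(X,P)$ as the quotient of $\Pi(X,P)$ by a Sylow $2$-subgroup, together with its branch set.
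\end{proof}

The map $\Pi$ sends $U$-orbit closures onto $U$-orbit closures, and preserves Hausdorff dimension and the hypothesis of Masur's criterion. Thus, it suffices to prove our theorems in strata with marked points, provided their number is odd in Theorem~\ref{thm:universal}\eqref{item:B1}.

\subsection{Continuous shears}

Let $\w$ be a translation structure on a surface $S$, with set of zeros $\Sigma$. A \emph{continuous form} $\theta$ on $S$ is a continuous function on the universal cover of $S$, taken modulo constants, which each deck transformation changes by a constant. We write $\theta(p)$ for its increment along a path $p$. This defines a class $[\theta]\in H^1(S,\Sigma;\C)$. Continuous forms are normed by their oscillation on a compact fundamental domain.

\begin{lem}\label{lem:shear}
Let $g\in G$, and let $\theta$ be a real continuous form which vanishes on the horizontal segments of $g\w$. Adding $\theta$ to the real parts of the charts of $g\w$ defines a translation structure $g\w+\theta$ on $S$. It has the same zeros and the same horizontal measured foliation as $g\w$. For a finite set $P\subset S\setminus\Sigma$, the marked surface $(g\w+\theta,P)$ depends continuously on $(g,\theta,P)$. Moreover,
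\begin{equation}\label{eq:equivariance}
u(s)(g\w+\theta)=u(s)g\w+\theta,\qquad g_t(g\w+\theta)=g_tg\w+e^t\theta .
\end{equation}
\end{lem}

\begin{proof}
Cover $S$ by finitely many round discs for $\w$, each containing no zero except possibly at its center. The horizontal rays of $g\w$ from the center cut such a disc into convex half-discs. On each of them, $\theta$ is given by a continuous function $f$ of the height, vanishing at the center. The new chart is the old one followed by $(a,b)\mapsto(a+f(b),b)$ on each half-disc. It is a homeomorphism onto an open subset of the same cone, and the transition maps are translations.

If $(g,\theta)$ converges, then these finitely many charts converge uniformly, and their inverses converge uniformly on compact sets. Hence, a triangulation of the limit by saddle connections persists, with converging edge vectors. This gives continuity. The identities~\eqref{eq:equivariance} hold in each chart.
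\end{proof}

\section{The Example}\label{sec:example}

\subsection{A cyclic cover}

Let $E=\R^2/\Z^2$, with $2$-torsion subgroup $E[2]$. The quotient $E/\pm1$ is a sphere, in which $E[2]$ maps to four points $z_1,z_2,z_3,\infty$, with $0\mapsto\infty$. Let $S$ be the compact Riemann surface
\[
w^{14}=(z-z_1)(z-z_2)(z-z_3),
\]
and let $T(z,w)=(z,e^{2\pi i/14}w)$. The map $\pi:S\to E$ given by $(z,w)\mapsto(z,w^7)$ is a cyclic cover with group $\langle T^2\rangle$, totally ramified over $E[2]$. Pulling back the flat structure of $E$, we get a surface in $\Hcal(6,6,6,6)$ tiled by $28$ squares. It is a square-tiled cyclic cover in the sense of~\cite{FMZ}. Let $\G$ be its group of orientation preserving affine homeomorphisms, and denote by $\bar\g$ the derivative of $\g\in\G$.

\begin{lem}\label{lem:affine}
\begin{enumerate}
\item The map $\g\mapsto\bar\g$ sends $\G$ onto $\SL(\Z)$, with kernel $\langle T^2\rangle$. Moreover, $T$ is central in $\G$, and $\pi\circ\g=\bar\g\circ\pi$.
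\item\label{item:cores} Every closed regular geodesic of $S$ is invariant under $T^2$.
\end{enumerate}
\end{lem}

\begin{proof}
An element of $\SL(\Z)$ acts on the sphere, fixing $\infty$ and permuting the $z_i$. It therefore preserves the monodromy of the cover, and lifts to an affine map commuting with $T$. Conversely, derivatives of affine maps preserve the lattice $\frac12\Z^2$ of relative periods.

The group of translation automorphisms acts freely on the $28$ squares, so it contains $\langle T^2\rangle$ as a normal subgroup. Any further element would descend to a translation of $E$ of order two. The local monodromies of $\pi$ are $(1,1,1,-3)\in(\Z/7)^4$, and no double transposition sends this vector to a multiple of itself. So there is no further element.

Finally, a closed geodesic of $E$ missing $E[2]$ maps homeomorphically to a curve enclosing two of the $z_i$. Its monodromy is $T^{\pm2}$, so its preimage in $S$ is connected.
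\end{proof}

\subsection{Monodromy}

Fix $R,L\in\G$ with $\bar R=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\bar L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. With $\kappa$ as in~\eqref{eq:lambda}, define elements of $\SL(\R)$ by
\[
\hat R=\begin{pmatrix}\cos(\pi/7)&(\kappa+1)/2\\(\kappa-1)/2&\cos(\pi/7)\end{pmatrix},\qquad \hat L=\hat R^{\mathsf T}.
\]

\begin{lem}\label{lem:monodromy}
There is a two-dimensional eigenspace $W\subset H^1(S,\Sigma;\C)$ of $T^*$, whose eigenvalue is a primitive $14$th root of unity, with the following property. In a suitable basis of $W$, the maps $R^*$ and $L^*$ act on row vectors as right multiplication by $\hat R$ and $\hat L$, up to roots of unity.
\end{lem}

\begin{proof}
Since $T$ fixes $\Sigma$ pointwise, its eigenspaces with eigenvalue different from $1$ are the same in absolute and in relative cohomology. The maps $R$ and $L^{-1}$ cover the two standard half twists generating the braid group on three strands. The action of this group on the cohomology of a cyclic cover is given by the reduced Burau representation; cf.~\cite{McMullen}. Precisely, for a primitive $14$th root of unity $\chi$, the $\chi$-eigenspace is two-dimensional and irreducible, and suitable lifts of the half twists satisfy the braid relation and have eigenvalues $1$ and $-\chi^{\pm1}$, the sign depending on conventions. We choose $\chi$ so that the latter eigenvalue is $e^{2\pi i/7}$.

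Dividing by $e^{\pi i/7}$, we obtain an irreducible pair $X,Y\in\SL(\C)$ with $XYX=YXY$ and $\tr X=\tr Y=2\cos(\pi/7)$. The matrix $XYX$ conjugates $X$ to $Y$ and has central square, so it has trace zero. As $\tr(XYX)=\tr X\tr(XY)-\tr Y$, we get $\tr(XY)=1$. The pair $(\hat R,\hat L^{-1})$ has the same three traces, and these determine an irreducible pair up to conjugacy.
\end{proof}

By Lemma~\ref{lem:affine}\eqref{item:cores},
\begin{equation}\label{eq:invisible}
\text{every class in $W$ vanishes on the core curve of every cylinder of $S$.}
\end{equation}

\subsection{Standing notation}\label{sec:notation}

We set
\[
\phi=RL,\qquad \Phi=\bar\phi=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad \Lambda=\tau^2,\qquad h^{(m)}=\phi^{-m}h\phi^m\quad(h\in\G).
\]
We view row vectors in $\R^2$ as $1$-forms on $E$ and on $S$, so that $\g^*$ acts on them as right multiplication by $\bar\g$. Let $x$ and $y$ be the unit vectors in the directions $(1,-\tau)$ and $(\tau,1)$. Then $\phi^*x=\Lambda^{-1}x$ and $\phi^*y=\Lambda y$. Let
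\[
\w=x+iy,\qquad \Vcal=G\w .
\]
The horizontal foliation of $\w$ is invariant under $\phi$, and has no saddle connections. We write $D\g\in G$ for the derivative of $\g$ in the coordinates $(x,y)$, so that $\g^*(g\w)=gD\g\,\w$ and $D\phi=\diag(\Lambda^{-1},\Lambda)$. The bottom row of $u(s)D\g$ consists of the coordinates of $\g^*y$. The stabilizer in $\G$ of either of the lines $\R x$ and $\R y$ is the abelian group $\langle\phi,T\rangle$.

The symmetric matrix $\hat R\hat L$ has trace $2+\kappa^2$, so its eigenvalues are $\Lambda^{\pm\lambda}$. Let $v\in W$ be a real unit eigenvector for the larger one. Thus, $\phi^*v=\mu v$ with $|\mu|=\Lambda^\lambda$. For $h\in\G$, let $\alpha(h)$ be the $y$-component of $h^*y$, and let $\beta(h)$ be the $v$-component of $h^*v$, both with respect to eigenbases of $\phi^*$. These numbers do not change when $h$ is replaced by $h^{(m)}$.

A \emph{word} is a finite product of the letters $R$ and $L$, without inverses. Taking derivatives gives a bijection from words to the matrices in $\SL(\Z)$ with non-negative entries. A \emph{detour} is a word which is not a power of $\phi$. Note that $\alpha(h)>0$ for every word $h$. Also, $\beta(R)\neq0$, because the symmetric part of $\hat R$ is positive definite.

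\section{The Extremal Geodesic and Proof of Theorem~\ref{thm:extremal}}\label{sec:extremal}

Let $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, so that $J\bar RJ=\bar L$ and $J\hat RJ=\hat L$. For $a\geq1$, set
\[
M_a=\bar R^aJ=\begin{pmatrix}a&1\\1&0\end{pmatrix},\qquad \hat M_a=\hat R^aJ .
\]
Up to a factor $J$ and a root of unity, the word $R^{a_1}L^{a_2}R^{a_3}\cdots$ acts by $M_{a_1}M_{a_2}\cdots$ on $\R^2$, and by $\hat M_{a_1}\hat M_{a_2}\cdots$ on $W$. We use Euclidean operator norms.

\begin{lem}\label{lem:continuants}
There are $c,C>0$ such that for all positive integers $a_1,\dots,a_N$,
\[
\norm{\hat M_{a_1}\cdots\hat M_{a_N}}\leq C\,(a_1\cdots a_N)^{-c}\,\norm{M_{a_1}\cdots M_{a_N}}^\lambda .
\]
\end{lem}

\begin{proof}
The matrix $\hat M_a$ is symmetric, with determinant $-1$ and trace $\kappa\sin(a\pi/7)/\sin(\pi/7)$. Hence,
\begin{equation}\label{eq:target}
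\log\norm{\hat M_a}=\arsinh\left(\frac{\kappa\,|\sin(a\pi/7)|}{2\sin(\pi/7)}\right).
\end{equation}
Moreover, $\hat M_1\hat M_2$ has determinant $1$, and the squares of its entries add up to $4.048917\ldots$, so that $\log\norm{\hat M_1\hat M_2}=0.66548\ldots$

Let $p_{-1}=0$, $p_0=1$ and $p_i=a_ip_{i-1}+p_{i-2}$. Put $\ell_i=\tau p_i+p_{i-1}$ and $t_i=p_{i-2}/p_{i-1}\in[0,1]$. Then $\ell_N$ is comparable to $\norm{M_{a_1}\cdots M_{a_N}}$, and $\tau^2=\tau+1$ gives
\begin{equation}\label{eq:source}
\frac{\ell_i}{\ell_{i-1}}=\tau\left(1+\frac{a_i-1}{\tau+t_i}\right),\qquad t_{i+1}=\frac1{a_i+t_i}.
\end{equation}
In particular, $t_i\leq1/2$ unless $a_{i-1}=1$. If $a_{i-1}=1$ and $a_{i-2}\leq3$, then $t_i\leq4/5$.

Cut the sequence $(a_i)$ into blocks as follows. Each digit $2$ which is preceded by a $1$ forms a block together with that $1$. Every other digit is a block by itself. The \emph{cost} of a block is the logarithm of the norm of the product of its matrices $\hat M_{a_i}$. Its \emph{budget} is the sum of the numbers $\lambda\log(\ell_i/\ell_{i-1})$ over its digits. Formulas~\eqref{eq:target} and~\eqref{eq:source} give the following table, in which $t$ refers to the last digit of the block.
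\[
\begin{array}{l|c|c|c}
\text{block}&\text{bound on }t&\text{cost}&\text{budget}\\\hline
1&1&\lambda\log\tau&\lambda\log\tau\\
2&1/2&<0.4341&>0.4436\\
3&1&<0.5328&>0.5361\\
a\geq4&1&<0.5328&>0.6363\\
1,2\ \text{ after a digit}\leq3&4/5&<0.6655&>0.6689\\
1,2\ \text{ otherwise}&1&<0.6655&>0.6573
\end{array}
\]
A block of the last kind has a deficit of less than $0.01$. Unless it is the first block, it follows a digit $a\geq4$. That digit has a surplus of more than $0.1$, which grows like $\lambda\log a$, and we charge the deficit to it. It follows that the total budget exceeds the total cost by at least $c\sum\log a_i-0.01$, for some $c>0$.
\end{proof}

Let $\G_0\subset\G$ be the finite subgroup of elements whose derivative is a rotation. Given $\g\in\G$, choose $\g_0\in\G_0$ such that the row vector $(\g\g_0^{-1})^*y$ has positive entries. The matrices $\Lambda^{-n}\Phi^n$ converge to $y^{\mathsf T}y$, so the derivative of $\phi^n\g\g_0^{-1}$ has positive entries for large $n$. After adjusting $\g_0$ by a power of $T^2$, we obtain
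\begin{equation}\label{eq:normal form}
\g=\phi^{-n}\,\mathbf w\,\g_0,\qquad \mathbf w\text{ a word beginning with }RL,\quad \g_0\in\G_0,
\end{equation}
where $n$ can be taken arbitrarily large. Let $r(\g)$ be the number of pairs of equal adjacent letters in $\mathbf w$. It does not depend on $n$. The following proposition contains Theorem~\ref{thm:extremal}.

\begin{prop}\label{prop:extremal}
There are $c,C>0$ such that $\norm{\g^*v}\leq C(1+r(\g))^{-c}\norm{\g^*y}^\lambda$ for all $\g\in\G$.
\end{prop}

\begin{proof}
The factor $\phi^{-n}$ multiplies both sides by $\Lambda^{-n\lambda}$, and $\g_0$ changes them by bounded factors. So we may assume $\g=\mathbf w$. Since $\Phi$ and $\hat R\hat L$ are symmetric, their normalized powers converge to the orthogonal projections onto $y$ and $v$. Hence,
\[
\norm{\mathbf w^*y}=\lim_{m\to\infty}\Lambda^{-m}\norm{(\phi^m\mathbf w)^*|_{\R^2}},\qquad
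\norm{\mathbf w^*v}=\lim_{m\to\infty}\Lambda^{-m\lambda}\norm{(\phi^m\mathbf w)^*|_W}.
\]
Now apply Lemma~\ref{lem:continuants} to the word $\phi^m\mathbf w$, and note that $\prod a_i\geq1+\sum(a_i-1)=1+r(\g)$.
\end{proof}

\section{The Key Compactness Proposition and Proof of Theorem~\ref{thm:model}}\label{sec:model}

\subsection{The model surface}

Let $\Ccal$ be the Banach space of complex continuous forms on $S$ whose class lies in $W$. The subspace $\Ccal_0$ of forms with class zero consists of continuous functions on $S$, modulo constants. On $\Ccal_0$ we use the oscillation over $S$ as the norm, and then $\G$ acts by isometries. On $\Ccal/\Ccal_0=W$, the map $\phi^*$ has the eigenvalue $\mu$, and one other eigenvalue of modulus less than $1$. Thus, $\mu$ is a simple eigenvalue of $\phi^*$ on $\Ccal$, and the rest of the spectrum lies in the closed unit disc. Let $\eta\in\Ccal$ be the eigenvector with $[\eta]=v$. Then
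\begin{equation}\label{eq:projection}
\mu^{-m}(\phi^m)^*\longrightarrow\big(\theta\mapsto(\text{$v$-component of }[\theta])\,\eta\big)\quad\text{in operator norm, as }m\to\infty .
\end{equation}
Since $T$ commutes with $\phi$, the form $\eta$ is an eigenvector of $T^*$.

If $p$ is a horizontal segment of $\w$, then $\eta(p)=\mu^{-m}\eta(\phi^mp)$, and $\phi^mp$ is shorter than $p$. Hence, $\eta(p)=0$. By Lemma~\ref{lem:shear}, we can define
\[
q=\w+\Re\eta .
\]
For $s\in\R$ and $\g\in\G$, pulling back by $\g$ gives an isomorphism
\begin{equation}\label{eq:orbit}
u(s)q\;\cong\;u(s)D\g\,\w+\Re\g^*\eta .
\end{equation}

\subsection{Limits of the displacement}

\begin{prop}[Key Compactness Proposition]\label{prop:key}
Let $\g_i\in\G$ be such that $\g_i^*y$ is bounded. After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item\label{item:zero} $\g_i^*\eta\to0$.
\item\label{item:spike} There are $j\geq0$, detours $h_1,\dots,h_j$, and $h_0\in\G$, such that
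\[
\g_i=h_1^{(m_1)}\cdots h_j^{(m_j)}h_0 ,
\]
where the integers $m_l$ depend on $i$, and $m_1-m_2,\dots,m_{j-1}-m_j,m_j$ tend to $+\infty$. Moreover,
\[
\g_i^*y\to\alpha(h_1)\cdots\alpha(h_j)\,h_0^*y,\qquad \g_i^*\eta\to\beta(h_1)\cdots\beta(h_j)\,h_0^*\eta\neq0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $\norm{\g_i^*v}$ is bounded below. By Proposition~\ref{prop:extremal}, $r(\g_i)$ is bounded, and $\norm{\g_i^*y}$ is bounded below. The word in~\eqref{eq:normal form} is then a product of boundedly many letters and powers of $\phi$. Along a subsequence, each exponent is constant or tends to infinity. Grouping the constant factors, we get
\[
\g_i=\phi^{n_0}h_1\phi^{n_1}\cdots h_j\phi^{n_j}h_0,
\]
with fixed detours $h_1,\dots,h_j$, a fixed $h_0\in\G$, and $n_1,\dots,n_j\to+\infty$. Let $n=n_0+\dots+n_j$. Then $\Lambda^{-n}\g_i^*y$ converges to $\alpha(h_1)\cdots\alpha(h_j)h_0^*y\neq0$. So $n$ is bounded, and we may assume that it is constant. Absorbing $\phi^n$ into $h_0$ gives the form in~\eqref{item:spike}. The limit of $\g_i^*\eta$ is given by~\eqref{eq:projection}.

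It remains to show that $\g_i^*v\to0$ implies $\g_i^*\eta\to0$. We first note that the powers of $R^*$ and $L^*$ are uniformly bounded on $\Ccal$. Indeed, some power $R'$ of $R$ preserves each cylinder in the fixed direction of $\bar R$, and fixes the boundaries pointwise. By~\eqref{eq:invisible}, any $\theta\in\Ccal$ is given on each closed cylinder by a single-valued function $f$. So $(R'^a)^*\theta-\theta$ is given by the functions $f\circ R'^a-f$, which vanish on the boundaries and are bounded independently of $a$. The same applies to $L$.

Write $\g_i=\phi^{-n}X_1\cdots X_N\g_0$ as in~\eqref{eq:normal form}, where the $X_l$ are alternately powers of $R$ and of $L$, and $n\geq i$. Let $y_l,v_l,\eta_l$ be the pullbacks of $y,v,\eta$ by $\phi^{-n}X_1\cdots X_l$. Fix a linear section $\iota:W\to\Ccal$, and let $b_l=\eta_l-\iota v_l\in\Ccal_0$. Then
\[
b_l=X_l^*b_{l-1}+(X_l^*\iota-\iota X_l^*)v_{l-1},
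\qquad\text{and so}\qquad
\norm{b_N}\leq\norm{b_0}+C\sum_{l=1}^N\norm{v_{N-l}} .
\]
Here $\norm{b_0}=O(|\mu|^{-n})$. Any two consecutive factors $X_l$ at least double the sum of the entries of a positive row vector. Since $y_N$ is bounded, Theorem~\ref{thm:extremal} gives $\norm{v_{N-l}}\leq C2^{-\lambda l/2}$. On the other hand, \eqref{eq:target} gives $\norm{v_{N-l}}\leq2^l\norm{v_N}$, which tends to $0$ with $i$ for each fixed $l$. By dominated convergence, $b_N\to0$. Hence, $\g_i^*\eta\to0$.
\end{proof}

\subsection{Passing to the stratum}

Let $\Ocal$ be the closure in $G\times\Ccal$ of the set $\{(u(s)D\g,\g^*\eta):s\in\R,\g\in\G\}$. The group $\G$ acts properly discontinuously on $\Ocal$ by $(g,\theta)\mapsto(gD\g,\g^*\theta)$. For $a>0$, let $d(a)=\diag(1/a,a)$. By Proposition~\ref{prop:key}, the projection $\Ocal\to G$ is proper, and every point of $\Ocal$ is $\G$-equivalent to one of the form
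\begin{equation}\label{eq:points}
(g,0)\qquad\text{or}\qquad(u(t)d(a),b\eta).
\end{equation}
Here $t\in\R$, and $(a,b)$ belongs to the countable set of pairs $\big(\prod\alpha(h_l),\prod\beta(h_l)\big)$ with $b\neq0$.

\begin{lem}\label{lem:thin}
If $u(s_i)\w$ leaves every compact subset of $\Vcal$, then along a subsequence $u(s_i)q$ contains cylinders with circumference tending to $0$ and area bounded below.
\end{lem}

\begin{proof}
The surfaces $u(s_i)\w$ contain such cylinders. Their core curves $c_i$ are not horizontal. Choose $p_i=g_{-t_i}u(s_i')$ such that $c_i$ is vertical and of unit length on $p_i\w$. Then $t_i\to\infty$, and $p_i\w$ stays in a compact subset of $\Vcal$. So we may assume that $p_iD\g_i$ converges for some $\g_i\in\G$. This forces $\g_i^*y\to0$, and hence $\g_i^*\eta\to0$ by Proposition~\ref{prop:key}. By Lemma~\ref{lem:shear}, the surfaces $p_iq\cong p_iD\g_i\,\w+e^{-t_i}\Re\g_i^*\eta$ have the same limit as $p_i\w$. Thus the cylinders persist on $p_iq$, with area bounded below. By~\eqref{eq:invisible}, the holonomy of their core curves is unchanged. It remains to apply $u(s_i)p_i^{-1}$.
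\end{proof}

\begin{prop}\label{prop:homeo}
The map $(g,\theta)\mapsto g\w+\Re\theta$ induces a homeomorphism from $\Ocal/\G$ onto $\overline{Uq}$. The surfaces with $\theta\neq0$ have no non-trivial translation automorphisms.
\end{prop}

\begin{proof}
The map is continuous by Lemma~\ref{lem:shear}. It is proper by Lemma~\ref{lem:thin} and the properness of $\Ocal\to G$. By~\eqref{eq:orbit}, its image is therefore $\overline{Uq}$.

To prove injectivity, suppose that $(g,\theta)$ and $(g',\theta')$ are as in~\eqref{eq:points} and give isomorphic surfaces. If $\theta=\theta'=0$, they are equivalent by the definition of $\G$. Assume that $\theta\neq0$. Apply $g_{-t}$ with $t=n\log\Lambda$, and pull back by $\phi^{-n}$. This replaces $(g,\theta)$ by
\begin{equation}\label{eq:renormalize}
\big(g_{-t}\,g\,g_t,\ (\Lambda\mu)^{-n}\theta\big),
\end{equation}
which converges to a point of $G\times\{0\}$ as $n\to\infty$. The same holds for $(g',\theta')$ if $\theta'\neq0$. If $\theta'=0$, it holds along a subsequence after pulling back by suitable elements of $\G$, since $\Vcal$ is closed.

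The mapping class group acts properly discontinuously on marked translation surfaces. So along a subsequence the isomorphisms represent a fixed mapping class, which identifies the two limits and hence comes from some $\g\in\G$. Now compare the components of the periods in the eigenspaces of $T^*$. For the renormalized pairs, we get $g'=gD\g$ and $[\theta']=\g^*[\theta]$. In particular, $\theta'\neq0$, so $D\g$ is upper triangular, and $\g\in\langle\phi,T\rangle$. Then $\theta'$ and $\g^*\theta$ are multiples of $\eta$ with the same class, so they are equal.

Applied to an automorphism, this argument gives $D\g=\mathrm{Id}$ and $\g^*\eta=\eta$, so that $\g$ is trivial.
\end{proof}

\subsection{The most efficient detour}

For $h\in\G$ with $\alpha(h)\neq0$, define its \emph{efficiency} by
\[
e(h)=|\beta(h)|/|\alpha(h)|^\lambda .
\]
It equals $1$ on $\langle\phi,T\rangle$. Suppose that in Proposition~\ref{prop:key} we have $\g_i^*(y,\eta)\to(ay,b\eta)$ with $b\neq0$. Then $h_0$ preserves the line $\R y$, so that
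\begin{equation}\label{eq:product}
h_0\in\langle\phi,T\rangle,\qquad |b|/|a|^\lambda=e(h_1)\cdots e(h_j).
\end{equation}

\begin{lem}\label{lem:efficient}
The function $e$ attains a maximum $e_*$ on the set of detours, and $0<e_*<1$. Let $h_*$ be a detour attaining it, and let $\alpha_*=\alpha(h_*)$ and $\beta_*=\beta(h_*)$. Then there is a finite set $F\subset\G$ containing $h_*$, with the following properties.
\begin{enumerate}
\item Each $h\in F$ has $\alpha(h)=\alpha_*$ and $\beta(h)=\beta_*$, and no two elements of $F$ are conjugate by a power of $\phi$.
\item If $\g^*(y,\eta)$ is close enough to $(\alpha_*y,\beta_*\eta)$, then $\g=h^{(m)}$ with $h\in F$ and $m\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h$ be a detour. Then $r((h\phi^n)^k)\geq k$ for $n\geq1$. Letting $n\to\infty$ in Proposition~\ref{prop:extremal} gives $e(h)^k\leq C(1+k)^{-c}$ for all $k$. Hence, $e(h)<1$.

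Let $e_*$ be the supremum, which is at least $e(R)>0$. Take a maximizing sequence of detours. Multiplying its terms on both sides by suitable powers of $\phi$, and passing to a subsequence, we get $\g_i\notin\langle\phi,T\rangle$ with $\g_i^*(y,\eta)\to(ay,b\eta)$, where $a\in[1,\Lambda]$ and $|b|=e_*a^\lambda$. Then~\eqref{eq:product} holds with $j\geq1$, and so $e_*=e(h_1)<1$.

Now let $\g_i$ be any sequence with $\g_i^*(y,\eta)\to(\alpha_*y,\beta_*\eta)$. Since $0<e_*<1$, \eqref{eq:product} forces $j=1$. So a subsequence has the form $(h_1h_0)^{(m_i)}$. It lies in a single $\langle\phi\rangle$-conjugacy class, on which $\alpha=\alpha_*$ and $\beta=\beta_*$. Conversely, by~\eqref{eq:projection}, each such class contains elements $\g$ with $\g^*(y,\eta)$ arbitrarily close to $(\alpha_*y,\beta_*\eta)$. It follows that there are finitely many such classes, and that no other elements come close to this point. Let $F$ be a set of representatives. For $h\in F$, we have $(h^{(m)})^*y=\alpha_*y+\Lambda^{-2m}c_hx$ with $c_h\neq0$, which excludes negative $m$.
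\end{proof}

For $h\notin\langle\phi,T\rangle$ with $\alpha(h)>0$, write $Dh=(H_{ij})$. Thus $H_{22}=\alpha(h)$. Let $\sigma(h)=H_{12}/H_{22}$, which is not zero. Then
\begin{equation}\label{eq:return}
u\big(-\sigma(h)\Lambda^{2m}\big)\,Dh^{(m)}=\begin{pmatrix}1/\alpha(h)&0\\ \Lambda^{-2m}H_{21}&\alpha(h)\end{pmatrix}\longrightarrow d(\alpha(h))\qquad(m\to\infty).
\end{equation}
Let $q_*=d(\alpha_*)\w+\Re(\beta_*\eta)$. A point $(g,\theta)\in\Ocal$ is determined up to the action of $U$ by the pair $(\Im g\w,\theta)$, and this pair lies in the closure of the $\G$-orbit of $(y,\eta)$. Hence, Proposition~\ref{prop:homeo} and Lemma~\ref{lem:efficient} yield the following.

\begin{lem}\label{lem:local}
There are $\delta_0>0$ and a neighborhood $O_*$ of $q_*$ such that $O_*\cap\overline{Uq}$ is the disjoint union of the arc $\{u(t)q_*:|t|<\delta_0\}$ and of relatively open arcs
\[
\{u(t-\sigma(h)\Lambda^{2m})q:|t|<\delta_0\}.
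\]
Here $(h,m)$ runs over all but finitely many elements of $F\times\Z_{\geq0}$. These arcs converge to the first one as $m\to\infty$. \qed
\end{lem}

\subsection{Conclusion of the proof of Theorem~\ref{thm:model}}

By~\eqref{eq:points} and Proposition~\ref{prop:homeo}, the set $\overline{Uq}\setminus\Vcal$ is a countable union of $U$-orbits, and contains $q$. The orbit $U\w$ is not periodic, so it equidistributes in $\Vcal$ by~\cite{DS}. Since $\Ocal/\G\to\Vcal$ is proper, every limit of the empirical measures of $Uq$ projects to the $G$-invariant measure on $\Vcal$. Such a limit gives no mass to the part of $\Ocal/\G$ lying over countably many horocycles. So it is that measure itself. This proves (2), and shows that $\Vcal\subset\overline{Uq}$. By Lemma~\ref{lem:local}, $\overline{Uq}$ is not locally connected, which proves (1).

Finally, suppose that $u(s_i)q\to q$ with $|s_i|\to\infty$. Then $(u(s_i)D\g_i,\g_i^*\eta)\to(\mathrm{Id},\eta)$ for an unbounded sequence $\g_i$. So~\eqref{eq:product} holds with $a=b=1$ and $j\geq1$, which contradicts $e_*<1$. \qed

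\section{Marked Points and Proof of Theorem~\ref{thm:universal}(\ref{item:B1})}\label{sec:marked}

\subsection{The motion of marked points}

Fix an odd integer $Q\geq1$; in Section~\ref{sec:dimension} it will be taken large. Call $\xi\in E^k$ \emph{non-degenerate} if its coordinates are distinct and do not lie in $E[2]$. For such $\xi$, let
\[
P(\xi)=\{z\in S:Q\,\pi(z)\in\{\xi_1,\dots,\xi_k\}\},\qquad q_\xi=(q,P(\xi)).
\]
The set $P(\xi)$ consists of $7Q^2k$ regular points. As in~\eqref{eq:orbit},
\begin{equation}\label{eq:marked orbit}
u(s)q_\xi\;\cong\;\big(u(s)D\g\,\w+\Re\g^*\eta,\ P(\bar\g^{-1}\xi)\big).
\end{equation}
Let $\psi=\Phi^2$, acting diagonally on $E^k$. The renormalization~\eqref{eq:renormalize} replaces $\xi$ by $\Phi^n\xi$. Therefore,
\begin{equation}\label{eq:Masur}
\text{if $(\psi^m\xi)_{m\geq0}$ accumulates at a non-degenerate point, then $q_\xi$ satisfies Masur's criterion.}
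\end{equation}
In this case $\xi$ is itself non-degenerate, since the degenerate points form a closed invariant set.

Let $h\notin\langle\phi,T\rangle$ have $\alpha(h)\neq0$. With $Y=2\Phi-3\,\mathrm{Id}$, define the integer matrices
\[
N_\pm(h)=5\bar h^{-1}\pm Y\bar h^{-1}Y .
\]
The eigenvalues of $Y$ are $\pm\sqrt5$. So $N_+(h)$ and $N_-(h)$ are the diagonal and off-diagonal parts of $10\bar h^{-1}$ in the eigenbasis of $\Phi$. The eigenvalues of $N_+(h)$ are $10\alpha(h)$ and its Galois conjugate. Thus, $N_+(h)$ is non-singular and depends only on $\alpha(h)$. A non-zero rational matrix which is off-diagonal in this basis is also non-singular, as the eigenlines are irrational. Since $\Phi^{-1}N_-(h)=N_-(h)\Phi$, we have
\begin{equation}\label{eq:record}
\big(\overline{h^{(m)}}\big)^{-1}\xi=N_+(h)\zeta+N_-(h)\psi^m\zeta\qquad\text{whenever }\xi=10\zeta .
\end{equation}

Finally, let $\Delta=\{w\in E:\psi^mw\to0\text{ as }|m|\to\infty\}$ be the group of homoclinic points. It is dense in $E$ and torsion-free.

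\subsection{Choice of the marked points}

Let $k\geq n+1$ be odd. We may assume that $K\subset[-1,1]^{k-1}$. Let $F$ and $h_*$ be as in Lemma~\ref{lem:efficient}. Write $N_+$ for the common value of $N_+(h)$ on $F$, and set $N_*=N_-(h_*)$. For $h\in F$ and $p\in\Z$, we have
\begin{equation}\label{eq:distinct}
N_-(h)\psi^p\neq N_*\qquad\text{unless }(h,p)=(h_*,0).
\end{equation}
Indeed, equality means that $h^{(p)}$ and $h_*$ have the same derivative. They then differ by a power of $T^2$, which is trivial since they have the same non-zero $\beta$. Hence, $h=h_*$, and $p=0$ because $N_*$ is non-singular.

The first coordinate of $\xi$ will serve as a flag which selects the relevant times. Fix a torsion point $o\in E^k$ such that $10\,o$ is non-degenerate, and fix $w\in\Delta\setminus\{0\}$. Let $Z$ be the closure of
\[
\{N_-(h)\psi^p(o_1+w):h\in F,\ p\in\Z\}\subset E,
\]
and let $z_*=N_*(o_1+w)$. As $|p|\to\infty$, the displayed points accumulate only at finitely many torsion points. So $Z$ is countable, and $z_*$ is isolated in $Z$. By~\eqref{eq:distinct}, and since $w$ is not torsion, $z_*$ arises only from $(h,p)=(h_*,0)$.

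Choose $\delta>0$ such that $E\setminus Z$ contains $k+3$ disjoint closed discs of radius $2\delta$. Let $\mathbf e\in\R^2$ be a unit vector which is horizontal for $\w$, and set
\[
K'=\{(\delta c_2\mathbf e,\dots,\delta c_k\mathbf e):(c_2,\dots,c_k)\in K\}\subset E^{k-1}.
\]
By density of $\Delta$, there are $w_1,w_2,\ldots\in\Delta^k$, all with first coordinate $w$, such that the set of limit points of the sequence $N_*(o+w_i)$ is $\{z_*\}\times K'$. Choose $0=m_0<m_1<m_2<\cdots$, all divisible by the period of $o$ under $\psi$. We take the gaps so large that $\psi^pw_i$ is within $2^{-i}$ of $0$ whenever $2|p|\geq\min(m_i-m_{i-1},m_{i+1}-m_i)$. For $w_0\in\Delta^k$, to be chosen shortly, define
\[
\zeta=o+w_0+\sum_{i\geq1}\psi^{-m_i}w_i,\qquad \xi=10\zeta .
\]
If $m_i$ denotes a term of the sequence closest to $m$, then dominated convergence gives
\begin{equation}\label{eq:shadow}
\psi^m\zeta-\psi^{m-m_i}(o+w_i)\longrightarrow0\qquad(m\to\infty).
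\end{equation}
Taking $m$ halfway between consecutive terms, we see that~\eqref{eq:Masur} applies.

Let $\mathcal L\subset E^k$ be the set of limit points of~\eqref{eq:record}, for $h\in F$ and $m\to\infty$. By~\eqref{eq:shadow}, the first coordinate of a point of $\mathcal L$ lies in $N_+\zeta_1+Z$. It equals $N_+\zeta_1+z_*$ exactly for the limits along which eventually $h=h_*$ and $m=m_i$. These limits form the set
\[
\mathcal L_*=N_+\zeta+\{z_*\}\times K' .
\]

We now choose $w_0$. Its first coordinate is chosen so that $N_+\zeta_1+z_*\notin E[2]$. There are then disjoint discs $B_2,\dots,B_k$ of radius $2\delta$ whose closures miss $(N_+\zeta_1+Z)\cup E[2]$. The other coordinates of $w_0$ are chosen so that $N_+\zeta_l$ is within $\delta/2$ of the center of $B_l$. Let $B_1$ be a small disc about $N_+\zeta_1+z_*$, which misses the other discs, the set $E[2]$, and the rest of $N_+\zeta_1+Z$. If a point of $\mathcal L$ has one coordinate in each of the open discs $B_l$, in any order, then its first coordinate must be the one in $B_1$. Hence,
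\begin{equation}\label{eq:isolate}
\{\xi'\in\mathcal L:\ \xi'\text{ has one coordinate in each }B_l\}=\mathcal L_* .
\end{equation}

\subsection{Conclusion of the proof}

Consider the points of $\overline{Uq_\xi}$ whose underlying surface lies in the neighborhood $O_*$ of Lemma~\ref{lem:local}. By Proposition~\ref{prop:homeo}, these surfaces have no automorphisms, and are identified with $S$ in a continuous way. The marked set of such a point is $P(\xi')$, where $\xi'$ is determined up to order and varies continuously. So there is an open set $O$ in the stratum of $q_\xi$ which meets $\overline{Uq_\xi}$ in precisely those points over $O_*$ for which $\xi'$ has one coordinate in each $B_l$.

Over the relatively open arcs in Lemma~\ref{lem:local}, the set $\overline{Uq_\xi}$ contains only points of $Uq_\xi$. Over $u(t)q_*$, it consists of the surfaces marked by $P(\xi')$ for non-degenerate $\xi'\in\mathcal L$, by~\eqref{eq:return} and~\eqref{eq:marked orbit}. Since $e_*<1$, the surface $q_*$ does not lie on $Uq$. Thus, \eqref{eq:isolate} gives
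\[
O\cap\big(\overline{Uq_\xi}\setminus Uq_\xi\big)=\{u(t)(q_*,P(\xi')):\ |t|<\delta_0,\ \xi'\in\mathcal L_*\}.
\]
As $\xi'$ varies in $\mathcal L_*$, the marked points move horizontally, and $\eta$ vanishes on horizontal segments. Therefore, the period coordinates are an injective affine function of $t$ and of the point of $K$. The number of marked points is odd, so Lemma~\ref{lem:cover} completes the proof. \qed

\section{Snowflakes, Simultaneous Returns, and Proof of Theorem~\ref{thm:dimension}}\label{sec:dimension}

\subsection{The snowflake metric}

For $(g,\theta)\in\Ocal$ and $\xi\in E^k$, let $\per(g,\theta,\xi)$ be the vector of integrals of $g\w+\Re\theta$ over a basis of $H_1(S,\Sigma;\Z)$, and over paths from $\Sigma$ to the points of $P(\xi)$. There are countably many choices of paths, and locally we let them vary continuously with $\xi$. For non-degenerate $\xi$, these are period coordinates. For nearby $\xi,\xi'\in E^k$, define
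\[
\varrho(\xi,\xi')=\max_l\Big(|x(\xi_l-\xi_l')|+|y(\xi_l-\xi_l')|^\lambda\Big).
\]
With this metric, $E^k$ is Ahlfors regular of dimension $k(1+1/\lambda)$.

\begin{lem}\label{lem:snowflake}
If $Q$ is large enough, then for all $a>0$ and $b\neq0$, the map $(t,\xi)\mapsto\per(u(t)d(a),b\eta,\xi)$ is locally bi-Lipschitz on $\R\times(E\setminus E[2])^k$, for the metric $|t-t'|+\varrho(\xi,\xi')$.
\end{lem}

\begin{proof}
The parameter $t$ is an affine function of the periods on $H_1(S,\Sigma;\Z)$, so we may take $t=0$. Moving $\xi_l$ changes the periods by $d(a)\w(p)+\Re b\eta(p)$, where $p$ runs over the lifts to $S$ of the displacement. The first term is the same for all lifts. The lifts are permuted by $T^2$, which multiplies $\eta$ by a primitive $7$th root of unity. Hence, the second terms add up to zero, and the largest of them is comparable to $\max_p|\eta(p)|$. It therefore suffices to show that
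\[
\max_p|\eta(p)|\asymp|y(p)|^\lambda .
\]

Since $\eta$ vanishes on horizontal segments, we may assume that the lifts are vertical and point upwards. Applying $\phi$ multiplies both sides by $\Lambda^\lambda$. So we may assume that they have a common length $\ell\in[1,\Lambda]$. Their initial points still form a fiber of $Q\pi$. The upper bound now follows from continuity of $\eta$.

For each $\ell$, some vertical segment of length $\ell$ missing $\Sigma$ has $\eta\neq0$. Otherwise, $\eta$ would be bounded on all regular vertical segments. It would then vanish on them, by applying $\phi$, and so we would have $\eta=0$. By compactness of $[1,\Lambda]$, there are $c>0$ and finitely many non-empty open subsets of $S$ such that, for each $\ell$, all upward segments of length $\ell$ starting in one of these sets have $|\eta|\geq c$. If $Q$ is large, then every fiber of $Q\pi$ meets each of these sets.
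\end{proof}

We fix such a $Q$ from now on.

\begin{proof}[Proof of Theorem~\ref{thm:universal}\eqref{item:B2}]
Let $\zeta\in E^3$ have dense forward orbit under $\psi$, and let $\xi=10\zeta$. Then~\eqref{eq:Masur} applies. By~\eqref{eq:points} and Lemma~\ref{lem:snowflake}, the part of $\overline{Uq_\xi}$ over $\Vcal$ has dimension at most $9$, and the rest has dimension at most $1+3(1+1/\lambda)$. By~\eqref{eq:return} and~\eqref{eq:record} with $h=R$, the closure contains the $U$-orbit of $\big(d(\alpha(R))\w+\Re\beta(R)\eta,P(\xi')\big)$ for every non-degenerate $\xi'$. So its dimension is $4+3/\lambda$, and we conclude by Lemma~\ref{lem:cover}.
\end{proof}

We also need two standard facts about invariant sets of $\psi$.

\begin{lem}\label{lem:entropy}
\begin{enumerate}
\item A non-empty compact $\psi$-invariant set $\Omega\subset E^k$ has Hausdorff dimension $(1+1/\lambda)h_{\mathrm{top}}(\psi|_\Omega)/\log\Lambda^2$ with respect to $\varrho$.
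\item Every number in $[0,k\log\Lambda^2)$ is the topological entropy of a minimal set of $\psi$ in $E^k$.
\end{enumerate}
\end{lem}

\begin{proof}
A $\varrho$-ball of radius $\Lambda^{-2n}$ is comparable to a Bowen ball for the time interval $[-n,n/\lambda]$. Counting such balls gives the upper bound in (1). The lower bound follows from the variational principle and the local entropy formula for two-sided Bowen balls, as in~\cite{Young}.

For (2), there are minimal aperiodic subshifts of any finite entropy~\cite{Grillenberger}. They embed in every mixing shift of finite type of larger entropy~\cite{Krieger}. Finally, $\psi$ is a finite-to-one factor of such a shift~\cite{Bowen}.
\end{proof}

\subsection{Simultaneous returns}

We now run two copies of the model orbit at different speeds.

\begin{prop}\label{prop:simultaneous}
There is a detour $h'_*$ with $\beta(h'_*)\neq0$ such that $c=\sigma(R)/\sigma(h'_*)$ is positive and has the following property. Let $|s_i|\to\infty$, and let
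\[
\g_i=h_1^{(m_1)}\cdots h_j^{(m_j)},\qquad \g_i'=h_1'^{(m_1')}\cdots h_{j'}'^{(m'_{j'})}
\]
be as in Proposition~\ref{prop:key}\eqref{item:spike}. Assume that $u(s_i)D\g_i$ and $u(s_i/c)D\g_i'$ are bounded. Then $j=j'=1$, and $\sigma(h_1)\Lambda^{2m_1}=c\,\sigma(h_1')\Lambda^{2m_1'}$ for large $i$.
\end{prop}

\begin{proof}
Let $c>0$ be arbitrary for now. Since $|s_i|\to\infty$, we have $j,j'\geq1$. The lower right entry of $D\g_i$ has a non-zero limit. So $-s_i$ is at bounded distance from the image of $0$ under the M\"obius transformation $D\g_i$. By~\eqref{eq:return},
\[
Dh^{(m)}(z)=\sigma(h)\Lambda^{2m}+\frac{z}{\alpha(h)\big(\alpha(h)+\Lambda^{-2m}H_{21}z\big)} .
\]
It follows that
\[
-s_i=\sigma(h_1)\Lambda^{2m_1}+
\begin{cases}
O(1),&j=1,\\
\big(\alpha(h_1)^{-2}\sigma(h_2)+o(1)\big)\Lambda^{2m_2},&j\geq2,
\end{cases}
\]
and similarly for $-s_i/c$. Compare the two expansions. As $m_1-m_1'$ is an integer, the leading terms agree exactly for large $i$. Hence, either $j=j'=1$, or both are at least $2$. In the latter case, the second terms agree as well, and so
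\begin{equation}\label{eq:two equations}
c\in\frac{\sigma(h_1)}{\sigma(h_1')}\Lambda^{2\Z},\qquad
c\,\frac{\alpha(h_1)^2}{\alpha(h_1')^2}\in\frac{\sigma(h_2)}{\sigma(h_2')}\Lambda^{2\Z}.
\end{equation}
We will choose $c$ so that~\eqref{eq:two equations} has no solution in detours.

Let $\Nm$ be the norm of $\Q(\sqrt5)$, so that $\Nm\Lambda=1$. For a detour $h$, let
\[
\nu(h)=\Nm\alpha(h)=H_{11}H_{22}=\tfrac1{100}\det N_+(h)\in\tfrac1{100}\Z\setminus\{0,1\}.
\]
Rescaling $x$ and $y$ multiplies all the numbers $\sigma(h)$ by a common factor. If we rescale them to be Galois conjugate, then $\sigma(h)$ has conjugate $H_{21}/H_{11}$, and norm $1-1/\nu(h)$. Thus, for any two detours,
\[
\Nm\frac{\sigma(h)}{\sigma(h')}=\frac{1-1/\nu(h)}{1-1/\nu(h')},\qquad \frac1{101}\leq\Big|1-\frac1{\nu(h)}\Big|\leq101 .
\]
Taking norms in~\eqref{eq:two equations}, we find that $\Nm c$ belongs to
\[
\mathcal N=\left\{\frac{1-1/\nu}{1-1/\nu'}:\ \nu,\nu'\in\tfrac1{100}\Z\setminus\{0,1\},\quad 101^{-2}\leq|\nu/\nu'|\leq101^2\right\}.
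\]
The only accumulation point of $\mathcal N$ is $1$.

A direct computation gives $\sigma(R^a)>0$ and $\alpha(R^a)=1+a/\sqrt5$ for $a\geq1$. So $\nu(R^a)=1-a^2/5$, and $\sigma(R)/\sigma(R^a)$ has norm $-(a^2-5)/(4a^2)$. These numbers are distinct and converge to $-1/4$. Hence, they do not lie in $\mathcal N$ for large $a$. We take $h'_*=R^a$, where $a$ is a large multiple of $7$. Then $\hat R^a=\pm\mathrm{Id}$, so $\beta(h'_*)\neq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dimension}}

Fix $k\geq4$ and $d$ as in the statement. By Lemma~\ref{lem:entropy}, there is a minimal set $\Omega\subset E^{2k}$ with $\varrho$-dimension $d-1$. Let $\zeta\in\Omega+\Delta^{2k}$, to be specified below. The set of limit points of $(\psi^m\zeta)_{m\geq0}$ is $\Omega$. Write $10\zeta=(\xi,\xi')\in E^k\times E^k$. With $c$ as in Proposition~\ref{prop:simultaneous}, and $e^{2t_0}=c$, let
\[
q_1=q_\xi,\qquad q_2=g_{t_0}q_{\xi'},\qquad\text{so that}\qquad u(s)q_2=g_{t_0}u(s/c)q_{\xi'} .
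\]
Slit each of $q_1$ and $q_2$ along a horizontal unit segment going right from a zero, and glue the two slits crosswise. Call the resulting surface $q^\#$. This operation commutes with $U$. We show that $\dim\overline{Uq^\#}=d$. By Lemma~\ref{lem:cover}, this gives the first assertion of the theorem. The second follows, since the interval for $k=9$ starts below $49$, and consecutive intervals overlap for $k\geq9$.

Let $h,h'$ be conjugates of detours by powers of $\phi$. Let $N_\pm$ act on $E^k\times E^k$ by $(N_\pm(h),N_\pm(h'))$. By~\eqref{eq:record}, the limit points of the pairs of configurations along $(h^{(m)},h'^{(m)})$, as $m\to\infty$, form the set
\begin{equation}\label{eq:double}
\mathcal L(h,h')=N_+\zeta+N_-\Omega .
\end{equation}
The map $N_-$ is finite-to-one and intertwines $\psi$ with $\psi^{-1}$. So $N_-\Omega$ is invariant, and has the same entropy as $\Omega$. Thus, $\mathcal L(h,h')$ has $\varrho$-dimension $d-1$.

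\subsubsection{The lower bound}

Take $(h,h')=(R,h'_*)$ and $s=t-\sigma(R)\Lambda^{2m}$. Then $s/c=t/c-\sigma(h'_*)\Lambda^{2m}$. By~\eqref{eq:return}, the surfaces underlying $u(s)q_1$ and $u(s)q_2$ converge as $m\to\infty$. Both limits are of the second kind in~\eqref{eq:points}, and have the same horizontal leaves as $\w$. In particular, there are finitely many possible limits of the slits. These are embedded segments of $S$, which do not depend on $t$ or $\zeta$.

Call a point of $E^{2k}$ \emph{good} if its two configurations are non-degenerate, and the corresponding marked sets miss the two slits and their possible limits. Good points form an open dense set. By compactness, some $z\in N_-\Omega$ has the property that all of its neighborhoods in $N_-\Omega$ have dimension $d-1$. Since $\Delta$ is dense, we can choose $\zeta$ so that both $10\zeta$ and $N_+\zeta+z$ are good.

For each good point of $\mathcal L(R,h'_*)$, the surfaces $u(s)q^\#$ converge along a subsequence. The limit is obtained by gluing the two limiting marked surfaces along one of the finitely many pairs of slits. Gluing is affine and injective in period coordinates. So Lemma~\ref{lem:snowflake} gives $\dim\overline{Uq^\#}\geq1+(d-1)$.

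\subsubsection{The upper bound}

Suppose that $u(s_i)q^\#\to q_\infty$ with $|s_i|\to\infty$. A cylinder of large height contains a closed geodesic missing the slit. Hence, by Lemma~\ref{lem:thin}, both $u(s_i)\w$ and $u(s_i/c)\w$ stay in a compact set. Choose $\g_i,\g_i'\in\G$ such that $u(s_i)D\g_i$ and $u(s_i/c)D\g_i'$ are bounded. By Proposition~\ref{prop:key}, we may assume that the data in~\eqref{eq:marked orbit} converge for both factors, to $(g,\theta,\xi_\infty)$ and $(g',\theta',\xi'_\infty)$. The limiting configurations may be degenerate.

We claim that the period coordinates of $q_\infty$ are the image of
\begin{equation}\label{eq:pair}
\big(\per(g,\theta,\xi_\infty),\ \per(g',\theta',\xi_\infty')\big)
\end{equation}
under one of countably many affine maps. Indeed, a triangulation of $q_\infty$ by saddle connections persists on $u(s_i)q^\#$. Its edges have bounded length, and cross the slits a bounded number of times. Slide each crossing along the slit to its initial zero. This writes each edge as a sum of boundedly many paths. Each of them is a slit, or a path of bounded length in one factor with endpoints among the zeros and marked points. Since the factors converge, the holonomy of the edge is an integer combination, with bounded coefficients, of the periods of the factors and the holonomy of the slit. Along a subsequence the coefficients are constant, and the claim follows.

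It remains to bound the dimension of the set of vectors~\eqref{eq:pair}. Coordinates of $\xi_\infty$ or $\xi'_\infty$ which lie in $E[2]$ take finitely many values, and we treat them as constants. There are three cases.
\begin{itemize}
\item If $\theta=\theta'=0$, then the dimension is at most $2(3+2k)$.
\item If exactly one of $\theta,\theta'$ vanishes, then by~\eqref{eq:points} and Lemma~\ref{lem:snowflake}, it is at most
\[
(3+2k)+1+k(1+1/\lambda)=4+(3+1/\lambda)k .
\]
\item If neither vanishes, then both sequences are as in Proposition~\ref{prop:key}\eqref{item:spike}. After multiplying them on the right by fixed elements of $\G$, we can apply Proposition~\ref{prop:simultaneous}. We find that $(\g_i,\g_i')=(h^{(m)},h'^{(m)})$, where $h,h'$ are conjugates of detours by powers of $\phi$, with $\sigma(h)=c\,\sigma(h')$. By~\eqref{eq:return}, we have $g=u(t)d(\alpha(h))$ and $g'=u(t/c)d(\alpha(h'))$ for a single $t\in\R$. Moreover, $\theta=\beta(h)\eta$, $\theta'=\beta(h')\eta$, and $(\xi_\infty,\xi_\infty')\in\mathcal L(h,h')$. There are countably many pairs $(h,h')$, so the dimension is at most $1+(d-1)$.
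\end{itemize}
For $k\geq4$, the first bound is smaller than the second, which is at most $d$ by hypothesis. This concludes the proof. \qed

\end{document}
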